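\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools, thm-restate}

\declaretheorem{theorem}
\declaretheorem[name=Definition]{definition}
\declaretheorem[name=Proposition]{proposition}
\declaretheorem[name=Lemma]{lemma}
\declaretheorem[name=Corollary]{corollary}
\declaretheorem[name=Example]{example}
\declaretheorem[name=Remark]{remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{An optimal transport approach to Euclidean embeddings of flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every flat torus of dimension $n$ embeds in Euclidean space with distortion at most $\frac94\sqrt n$. This matches the lower bound of Khot and Naor up to a constant factor, and removes the logarithm from the upper bound $O(\sqrt{n\log n})$ of Agarwal, Regev and Tang. The embedding is read off from the Hessian of a piecewise affine optimal transport potential on the reciprocal torus. We also reduce the dimension of the target to $O(n\log n)$, prove a Gaussian bound for the areas of Voronoi facets, and use this bound to construct a convex polytope of surface area $O(\sqrt{n\log n})$ whose integer translates tile $\R^n$.
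\end{abstract}

\tableofcontents

\section{Introduction}
Let $\Lambda$ be a lattice of full rank in $\R^n$. The quotient $\R^n/\Lambda$ is a flat torus, with distance function
$$ d(x,y)=\min_{\lambda\in\Lambda}|x-y-\lambda|. $$
A map $f$ from this torus to a normed space is said to have \emph{distortion at most $K$} if there is $r>0$ such that
$$ r\,d(x,y)\le \|f(x)-f(y)\|\le K r\,d(x,y) $$
for all $x$ and $y$. We consider the problem, going back to Khot and Naor \cite{KN}, of finding the order of growth of the least $K$ for which every flat $n$-torus admits such a map into Hilbert space. They proved that for each $n$ there is a flat $n$-torus all of whose embeddings in $L_1$, and hence in Hilbert space, have distortion at least $c\sqrt n$.\footnote{The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. All lattices have full rank in the space that contains them.} Haviv and Regev \cite{HR} obtained the upper bound $O(n\sqrt{\log n})$. Agarwal, Regev and Tang \cite{ART} improved it to $O(\sqrt{n\log n})$, which is the best earlier bound known to us. The following theorem closes the gap.

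\begin{theorem}
\label{thm:main}
Every flat torus of dimension $n$ embeds in a finite dimensional Euclidean space with distortion at most $\frac94\sqrt n$.
\end{theorem}

For $1\le p\le 2$, Hilbert space embeds isometrically in $L_p$ and $L_p$ embeds isometrically in $L_1$. The worst distortion of a flat $n$-torus in $L_p$ is therefore of exact order $\sqrt n$ for all these $p$.

\subsection{Geometric formulation}
The embedding is explicit, and to describe it we need some notation from the geometry of numbers. For a lattice $L\subset\R^n$, let $\det L$ be its covolume, $\lambda_1(L)$ the length of a shortest nonzero vector, and
$$ L^*=\{k\in\R^n: \ip{k}{t}\in\Z \text{ for all } t\in L\} $$
the reciprocal lattice. The Voronoi cell $P=P(L)$ consists of the points which are at least as close to the origin as to any other point of $L$. Each facet of $P$ is of the form $F_t=P\cap(P+t)$ for a unique $t\in L$, and we write $R(L)$ for the set of these \emph{facet vectors}. To $t\in R(L)$ we attach the weight
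\begin{equation}
\label{eq:weights}
w_t=\frac{|F_t|}{2\,|t|\,\det L},
\end{equation}
where $|F_t|$ is the $(n-1)$-dimensional volume of the facet. Finally, put $\chi(s)=e^{2\pi i s}$.

\begin{restatable}{theorem}{thmEmbedding}
\label{thm:embedding}
Let $\Lambda\subset \R^n$ be a lattice and let $L=\Lambda^*$. The map
$$ f:\R^n/\Lambda\to\C^{R(L)},\qquad f(x)=\big(\sqrt{w_t}\,\chi(\ip{t}{x})\big)_{t\in R(L)} $$
satisfies, for all $x$ and $y$,
$$ \frac{2.8}{\sqrt n}\,d(x,y)\le\|f(x)-f(y)\|\le 2\pi\,d(x,y). $$
\end{restatable}

Since $2\pi/2.8<9/4$, Theorem~\ref{thm:main} is a consequence of Theorem~\ref{thm:embedding}.

\begin{remark}
The embeddings in \cite{HR,ART} are built from periodic Gaussians. Each Gaussian detects distances of one order of magnitude, and the factor $\sqrt{\log n}$ appears when different scales are combined. The weights \eqref{eq:weights} handle all scales at once. Embeddings by weighted characters were studied by Heimendahl, L\"ucke, Vallentin and Zimmermann \cite{HLVZ}, who expressed the search for the best weights as a semidefinite program. Our contribution is a choice of weights that works for every lattice. We do not claim that the constant $9/4$ is optimal.
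\end{remark}

\subsection{Optimal Transport Interpretation}
The embedding can be interpreted in terms of the work of Hultgren and \"Onnheim \cite{HO} on Monge-Amp\`ere equations on compact Hessian manifolds. They define the Legendre transform by a supremum over affine functions on the universal cover. This keeps non-smooth potentials within a fixed K\"ahler class, and it turns the Monge-Amp\`ere equation with an atomic right hand side into a quasi-periodic tiling by convex polytopes. Our tiling corresponds to the case of a single atom, not on the torus that is to be embedded, but on the reciprocal torus $\R^n/L$. The Legendre transform of the solution is then
\begin{equation}
\label{eq:potential}
\Phi(y)=\max_{\lambda\in L}\Big(\ip{y}{\lambda}-\frac{|\lambda|^2}{2}\Big),
\end{equation}
which is Voronoi's classical generatrix \cite{Vor}. Its gradient $T=\nabla\Phi$ is the periodic optimal transport map from Lebesgue measure to the measure $(\det L)\sum_{\lambda\in L}\delta_\lambda$.

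The Hessian of $\Phi$ is a measure carried by the facets of the tiling, and its mean over a period is $\sum_t w_t\,t\otimes t$. On the other hand, $\Phi-|y|^2/2$ is periodic, so $\Phi$ lies in the K\"ahler class of the flat metric. The mean of the Hessian depends only on the class, and hence
\begin{equation}
\label{eq:class}
\sum_{t\in R(L)}w_t\,t\otimes t=I.
\end{equation}
Both inequalities in Theorem~\ref{thm:embedding} come from \eqref{eq:class}. The upper one is immediate. For the lower one we compose a character with the transport map, which gives the unimodular function $\psi=\chi(\ip{x}{T(\cdot)})$. Identity \eqref{eq:class} bounds the variation of $\psi$ in terms of $\|f(x)-f(0)\|$. But all frequencies of $\psi$ lie in $x+\Lambda$, so $\psi$ must oscillate when $x$ is far from $\Lambda$.

As \eqref{eq:potential} is explicit, we do not need the existence theory of \cite{HO}, and we prove the required facts directly. Several of the tools have close relatives elsewhere. Identities like \eqref{eq:class}, and estimates for translates of piecewise constant functions obtained by counting the facets crossed by a segment, are standard in finite volume methods \cite{EGH}. Crossings of Voronoi facets were also counted by Bonifas and Dadush \cite{BD}. Comparing an $L^1$ bound for translates with the $L^2$ decay of the heat flow is the idea of Ledoux's proof of Buser's inequality \cite{Led}.

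\subsection{Further results}
The set $R(L)$ can have $2(2^n-1)$ elements. In Section~\ref{sec:dimension} we show that the target can be made much smaller.

\begin{restatable}{theorem}{thmDimension}
\label{thm:dimension}
Every flat torus of dimension $n$ embeds with distortion at most $3\sqrt n$ in a Euclidean space of dimension at most $Cn\log(2n)$.
\end{restatable}

There is also a discrete consequence of Theorem~\ref{thm:main}.

\begin{restatable}{corollary}{corCayley}
\label{cor:cayley}
A finite abelian group, equipped with the word metric given by $n$ generators, embeds in Euclidean space with distortion at most $\frac94 n$.
\end{restatable}

This is sharp up to the constant, since it is shown in \cite{KN} that suitable quotients of $\mathbb F_2^n$ by linear codes require distortion at least $cn$.

\subsection{Convex tiles with small boundary}
The last two sections concern the tilings themselves. Applying Theorem~\ref{thm:embedding} to a projection of the lattice, we obtain the following estimate for a single facet.

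\begin{restatable}{theorem}{thmFacet}
\label{thm:facet}
Let $L\subset\R^n$ be a lattice, $n\ge2$. Then every $t\in R(L)$ satisfies
$$ \frac{|t|\,|F_t|}{\det L}\le\exp\left(-\frac{|t|^2\lambda_1(L^*)^2-1}{4n}\right). $$
\end{restatable}

We use this to look for tiles of $\Z^n$ with small surface area. The cube has surface area $2n$, while the isoperimetric inequality gives the lower bound $c\sqrt n$. Kindler, O'Donnell, Rao and Wigderson \cite{KORW} attained the order $\sqrt n$ with tiles that are not convex. For convex tiles, the best bound known to us is $n^{1/2+o(1)}$, due to Naor and Regev \cite{NR}; the factor by which their bound exceeds $\sqrt n$ grows faster than any power of $\log n$. In the language of \cite{HO} the K\"ahler class of the potential can be chosen independently of the metric in which areas are measured. A random choice of class gives

\begin{restatable}{theorem}{thmTile}
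\label{thm:tile}
For every $n\ge2$ there is a centrally symmetric convex polytope in $\R^n$ whose translates by $\Z^n$ tile $\R^n$ and whose surface area is at most $C\sqrt{n\log n}$.
\end{restatable}

\begin{remark}
Unlike Theorem~\ref{thm:main}, this result is not known to be sharp. We do not determine whether a convex tile of $\Z^n$ can have surface area $O(\sqrt n)$.
\end{remark}

\section{Geometric Setting}
\label{sec:setting}
Throughout this section $L\subset\R^n$ is a lattice, $P$ is its Voronoi cell and $R=R(L)$. We recall some classical facts \cite{Vor}. The cells $\lambda+P$, $\lambda\in L$, form a face-to-face tiling of $\R^n$. The set $R$ is finite and symmetric, and its elements are primitive vectors of $L$. The facet $F_t$ lies in the hyperplane $\ip{y}{t}=|t|^2/2$, and $F_{-t}=-F_t=F_t-t$. In particular $w_{-t}=w_t$ and $t/2\in F_t$, so that $R\subset 2P$.

If $g$ is an $L$-periodic function, we denote its mean by
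$$ [g]=\frac1{\det L}\int_P g(y)\,dy. $$

\subsection{The transport map}
The potential \eqref{eq:potential} can be written as
$$ \Phi(y)=\frac{|y|^2}2-\frac{\dist(y,L)^2}2. $$
It is affine on each cell, and $T=\nabla\Phi$ equals $\lambda$ on the interior of $\lambda+P$. Thus $T$ is defined almost everywhere, and $T(y)-y$ is bounded and $L$-periodic. We begin by describing the increments of $T$.

\begin{definition}
Fix $h\in\R^n$ and $t\in R$. If $\ip{t}{h}>0$, we let $N_t(y)$ be the number of $\lambda\in L$ such that the segment from $y$ to $y+h$ meets $\lambda+F_t$. Otherwise we put $N_t(y)=0$.
\end{definition}

\begin{lemma}
\label{lem:crossing}
For almost every $y$,
\begin{equation}
\label{eq:telescope}
T(y+h)-T(y)=\sum_{t\in R}N_t(y)\,t.
\end{equation}
Moreover, $N_t$ is $L$-periodic and $[N_t]=2w_t\max(\ip{t}{h},0)$.
\end{lemma}
\begin{proof}
For $y$ outside a null set, both endpoints of the segment lie in the interiors of cells, and the segment misses all faces of dimension at most $n-2$ and all facets parallel to $h$. It then passes through finitely many cells. Whenever it leaves a cell $\lambda+P$, it does so through a facet $\lambda+F_t$ with $\ip{t}{h}>0$, and enters $\lambda+t+P$. Each such passage is counted exactly once on the right hand side of \eqref{eq:telescope}, which proves that formula.

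Suppose that $\ip{t}{h}>0$. The segment meets $\lambda+F_t$ if and only if $y-\lambda$ lies in the prism $\{z-sh: z\in F_t,\ 0\le s\le1\}$. Summing over $\lambda$ and integrating over $P$, we see that $\int_PN_t$ is the volume of this prism, which is $|F_t|\ip{t}{h}/|t|$. The claim follows from \eqref{eq:weights}.
\end{proof}

\subsection{The mean Hessian}
We can now verify \eqref{eq:class}.

\begin{proposition}
\label{prop:class}
For every $h\in\R^n$ we have $\sum_{t\in R}w_t\ip{t}{h}\,t=h$. In particular,
$$ \sum_{t\in R}w_t\ip{t}{h}^2=|h|^2,\qquad \sum_{t\in R}w_t|t|^2=n. $$
\end{proposition}
\begin{proof}
Since $T(y)-y$ is periodic, the left hand side of \eqref{eq:telescope} has mean $h$. By Lemma~\ref{lem:crossing} the right hand side has mean
$$ \sum_{t\in R}2w_t\max(\ip{t}{h},0)\,t=\sum_{t\in R}w_t\ip{t}{h}\,t, $$
where we have paired $t$ with $-t$. The last two identities follow by taking the inner product with $h$ and by taking the trace.
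\end{proof}

\begin{example}
If $L=\Z^n$, then $R$ consists of the coordinate vectors and their negatives, each with weight $1/2$. The map in Theorem~\ref{thm:embedding} is, up to an isometry, the standard embedding of a product of circles. Its distortion is $\pi/2$.
\end{example}

\begin{example}
Let $L$ be the hexagonal lattice with $\lambda_1(L)=1$. Then $\det L=\sqrt3/2$, and $P$ has six edges of length $1/\sqrt3$. Each of the six shortest vectors has weight $1/3$.
\end{example}

\section{The distortion estimate}
\label{sec:distortion}
We keep the notation of Section~\ref{sec:setting}.

\begin{definition}
For $\xi\in\R^n$, let $D_L(\xi)\ge0$ be given by
$$ D_L(\xi)^2=\sum_{t\in R}w_t\,|\chi(\ip{t}{\xi})-1|^2. $$
\end{definition}

The function $D_L$ is periodic with respect to $L^*$. The main estimate is the following.

\begin{proposition}
\label{prop:symbol}
For every lattice $L\subset\R^n$ and every $\xi\in\R^n$,
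$$ \frac{2.8}{\sqrt n}\dist(\xi,L^*)\le D_L(\xi)\le 2\pi\dist(\xi,L^*). $$
\end{proposition}

Let us first deduce the results of the introduction from it.

\thmEmbedding*
\begin{proof}
We have $L^*=\Lambda$, so $f$ is well defined on $\R^n/\Lambda$. Moreover $\|f(x)-f(y)\|=D_L(x-y)$ and $d(x,y)=\dist(x-y,L^*)$.
\end{proof}

\corCayley*
\begin{proof}
Write the group as $\Z^n/\Lambda$, with the generators corresponding to the coordinate vectors. The word distance from $x$ to $y$ is the least $\ell_1$ norm of a vector in $x-y+\Lambda$. It therefore lies between $d(x,y)$ and $\sqrt n\,d(x,y)$, where $d$ is the distance in $\R^n/\Lambda$. Now apply Theorem~\ref{thm:main}.
\end{proof}

The proof of Proposition~\ref{prop:symbol} rests on two estimates for the function
$$ \psi(y)=\chi(\ip{\xi}{T(y)}). $$
Translating $y$ by an element of $L$ multiplies $\psi$ by a constant of modulus one. For fixed $h$, the function $|\psi(\cdot+h)-\psi|$ is thus $L$-periodic, and we let $\omega(h)$ be its mean.

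\begin{lemma}
\label{lem:upper}
For every $h\in\R^n$ we have $\omega(h)\le D_L(\xi)\,|h|$.
\end{lemma}
\begin{proof}
By \eqref{eq:telescope} and the inequality $|\chi(s+s')-1|\le|\chi(s)-1|+|\chi(s')-1|$,
$$ |\psi(y+h)-\psi(y)|\le\sum_{t\in R}N_t(y)\,|\chi(\ip{t}{\xi})-1| $$
almost everywhere. We take means using Lemma~\ref{lem:crossing}, pair $t$ with $-t$, and apply the Cauchy-Schwarz inequality. This gives
$$ \omega(h)\le\sum_{t\in R}w_t\,|\ip{t}{h}|\,|\chi(\ip{t}{\xi})-1|\le D_L(\xi)\Big(\sum_{t\in R}w_t\ip{t}{h}^2\Big)^{1/2}. $$
The last factor equals $|h|$ by Proposition~\ref{prop:class}.
\end{proof}

\begin{lemma}
\label{lem:lower}
Let $h$ be a centered Gaussian vector with covariance $s^2I$. Then
$$ \E\,\omega(h)\ge1-\exp\big(-2\pi^2s^2\dist(\xi,L^*)^2\big). $$
\end{lemma}
\begin{proof}
Write $\psi(y)=\chi(\ip{\xi}{y})\,g(y)$, where $g(y)=\chi(\ip{\xi}{T(y)-y})$. The function $g$ is $L$-periodic and has modulus one. Its Fourier coefficients $a_k$, $k\in L^*$, therefore satisfy $\sum_k|a_k|^2=1$, and Parseval's formula gives
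$$ \big[\psi(\cdot+h)\,\overline\psi\big]=\sum_{k\in L^*}|a_k|^2\,\chi(\ip{\xi+k}{h}). $$
For complex numbers $u$ and $v$ of modulus one, $|u-v|\ge\frac12|u-v|^2=1-\operatorname{Re}(u\bar v)$. Hence
$$ \omega(h)\ge1-\sum_{k\in L^*}|a_k|^2\cos\big(2\pi\ip{\xi+k}{h}\big). $$
The expectation of the cosine is $\exp(-2\pi^2s^2|\xi+k|^2)$, and $|\xi+k|\ge\dist(\xi,L^*)$ for all $k\in L^*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:symbol}]
Put $r=\dist(\xi,L^*)$. By periodicity we may assume that $|\xi|=r$. Since $|\chi(s)-1|\le2\pi|s|$, Proposition~\ref{prop:class} gives $D_L(\xi)\le2\pi r$.

For the lower bound we may assume that $r>0$. Let $h$ be as in Lemma~\ref{lem:lower} with $s=1/(\sqrt2\,\pi r)$. Then $\E|h|\le s\sqrt n$, and Lemmas~\ref{lem:upper} and~\ref{lem:lower} yield
$$ 1-e^{-1}\le D_L(\xi)\,\frac{\sqrt n}{\sqrt2\,\pi r}. $$
It remains to observe that $\sqrt2\,\pi(1-e^{-1})>2.8$.
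\end{proof}

\section{Reduction of the dimension}
\label{sec:dimension}
We prove Theorem~\ref{thm:dimension} by composing $f$ with a random linear map. The point is to bound the metric entropy of the secants of $f$ independently of the lattice. We will use the following published results.

\begin{itemize}
\item[(a)] Banaszczyk's transference theorem \cite{Ban}. For any lattice $L$ in an $n$-dimensional Euclidean space, $L^*$ contains $n$ linearly independent vectors of length at most $n/\lambda_1(L)$.
\item[(b)] Warren's theorem \cite{War}. If $m\ge p$, then $m$ real polynomials of degree at most $\Delta$ in $p$ variables realize at most $(4e\Delta m/p)^p$ sign vectors in $\{-1,1\}^m$.
\item[(c)] Dudley's inequality and the matrix deviation inequality \cite[Chapters 8 and 9]{Ver}. Let $S=-S$ be a subset of the unit sphere of a Euclidean space, and let $M(\epsilon)$ be the largest size of an $\epsilon$-separated subset of $S$. If $G$ is a matrix with $N$ rows and independent standard Gaussian entries, then
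$$ \E\sup_{v\in S}\big|\,|Gv|-\sqrt N\,\big|\le C\int_0^2\sqrt{\log M(\epsilon)}\,d\epsilon. $$
\end{itemize}

The first lemma is a variant of an observation of Hunkenschr\"oder, Reuland and Schymura \cite{HRS}.

\begin{lemma}
\label{lem:frame}
There are linearly independent $k_1,\dots,k_n\in L^*$ such that $|\ip{t}{k_j}|\le n^{3/2}$ for all $t\in R(L)$ and all $j$.
\end{lemma}
\begin{proof}
By John's theorem there is a centered ellipsoid $B$ with $B\subset2P\subset\sqrt n\,B$. The interior of $2P$ contains no nonzero point of $L$. Hence $\lambda_1(L)\ge1$ for the Euclidean structure with unit ball $B$. By (a), there are independent $k_j\in L^*$ with $|\ip{y}{k_j}|\le n$ for all $y\in B$. The lemma follows since $R(L)\subset2P\subset\sqrt n\,B$.
\end{proof}

Let $f$ be the map of Theorem~\ref{thm:embedding}. We regard its target as a real Euclidean space and put
$$ S=\left\{\frac{f(x)-f(y)}{\|f(x)-f(y)\|}: x,y\in\R^n/\Lambda,\ x\ne y\right\}. $$
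The next proof follows the usual sampling argument for classes of finite Vapnik-Chervonenkis dimension (see \cite[Chapter 8]{Ver}).

\begin{lemma}
\label{lem:entropy}
For $0<\epsilon\le2$, an $\epsilon$-separated subset of $S$ has at most $(30n^3/\epsilon)^{8n}$ elements.
\end{lemma}
\begin{proof}
Write $x=\sum_j\theta_jk_j$, with $k_j$ as in Lemma~\ref{lem:frame}. Then
$$ \chi(\ip{t}{x})=\prod_{j=1}^n\chi(\theta_j)^{\ip{t}{k_j}}, $$
where the exponents are integers of absolute value at most $n^{3/2}$. It follows that for each fixed vector $g$, the number $\ip{g}{f(x)-f(y)}$ is a real polynomial of degree at most $n^3$ in $4n$ variables, namely $\cos2\pi\theta_j$, $\sin2\pi\theta_j$ and their counterparts for $y$.

Consider an $\epsilon$-separated subset with $M\ge2$ elements. A uniformly random hyperplane through the origin separates two given elements with probability at least $\epsilon/\pi$. Take $m=4n+\lceil2\pi\epsilon^{-1}\log M\rceil$ independent such hyperplanes. The probability that none of them separates a given pair is at most $M^{-2}$. We can therefore fix $m$ hyperplanes with respect to which the $M$ points have distinct sign vectors in $\{-1,1\}^m$. Putting $u=M^{1/(4n)}$ and applying (b), we get
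$$ u\le en^3\,\frac m{4n}\le en^3\Big(2+\frac{2\pi}\epsilon\log u\Big)\le\frac{30n^3}\epsilon\sqrt u. $$
Thus $u\le(30n^3/\epsilon)^2$, as required.
\end{proof}

\thmDimension*
\begin{proof}
By Lemma~\ref{lem:entropy}, the integral in (c) is at most $C\sqrt{n\log(2n)}$. If $N$ is a sufficiently large constant multiple of $n\log(2n)$, there is thus a matrix $G$ with $N$ rows such that $0.9\sqrt N\le|Gv|\le1.1\sqrt N$ for all $v\in S$. The distortion of $G\circ f$ is at most $\frac{11}9\cdot\frac94\sqrt n<3\sqrt n$.
\end{proof}

\section{Areas of facets}
\label{sec:facets}
A facet $F_t$ is contained in a copy of the Voronoi cell of the projection of $L$ along $t$, with the walls pushed inwards. The amount by which they move is governed by a character of the projected lattice, and this is where Proposition~\ref{prop:symbol} enters.

\thmFacet*
\begin{proof}
Let $L'\subset t^\perp$ be the orthogonal projection of $L$. Since $t$ is primitive, $L'$ is a lattice of covolume $\det L/|t|$, and for each $s\in L'$ there is a unique $\theta_s\in[0,1)$ with $s+\theta_st\in L$. Let $P'\subset t^\perp$ be the Voronoi cell of $L'$, with facets $F'_s$ and weights $w'_s$, $s\in R(L')$. The quantity to be estimated is $|F_t|/|P'|$.

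Suppose that $y\in t^\perp$ and $t/2+y\in F_t$. This point is at least as close to the origin as to $s+\theta_st$, which means that
$$ 2\ip{y}{s}\le|s|^2-b_s,\qquad\text{where } b_s=\theta_s(1-\theta_s)|t|^2. $$
Consequently $F_t-t/2\subset K_1$, where for $0\le\alpha\le1$ we put
$$ K_\alpha=\{y\in t^\perp: 2\ip{y}{s}\le|s|^2-\alpha b_s\text{ for all } s\in R(L')\}. $$
We have $K_0=P'$ and $K_\alpha\supset(1-\alpha)K_0+\alpha K_1$, and similarly on every subinterval of $[0,1]$. By the Brunn-Minkowski inequality, $\log|K_\alpha|$ is a concave function of $\alpha$. The hyperplane containing $F'_s$ moves inwards with speed $b_s/(2|s|)$. By the first variation formula for the volume of a polytope (see \cite[Section 7.5]{Sch}), the right derivative of $\log|K_\alpha|$ at $\alpha=0$ is
$$ -\frac1{|P'|}\sum_{s\in R(L')}|F'_s|\frac{b_s}{2|s|}=-\sum_{s\in R(L')}w'_sb_s. $$
Concavity now gives
\begin{equation}
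\label{eq:concave}
\frac{|F_t|}{|P'|}\le\frac{|K_1|}{|K_0|}\le\exp\Big(-\sum_{s\in R(L')}w'_sb_s\Big).
\end{equation}

The map $s\mapsto\theta_s$ induces a homomorphism $L'\to\R/\Z$. Hence there is $\xi\in t^\perp$ with $\theta_s\equiv\ip{s}{\xi}$ modulo $\Z$ for all $s\in L'$. We may change $\xi$ by an element of the reciprocal lattice $(L')^*\subset t^\perp$, and so assume that $|\xi|=\dist(\xi,(L')^*)$. For $0\le\theta\le1$ we have
$$ |\chi(\theta)-1|^2\le4\sin(\pi\theta)\le4\pi\min(\theta,1-\theta)\le8\pi\,\theta(1-\theta). $$
Applying Proposition~\ref{prop:symbol} to $L'$, we obtain
\begin{equation}
\label{eq:slope}
\sum_{s\in R(L')}w'_sb_s\ge\frac{|t|^2}{8\pi}D_{L'}(\xi)^2\ge\frac{(2.8)^2}{8\pi}\cdot\frac{|t|^2|\xi|^2}{n-1}\ge\frac{|t|^2|\xi|^2}{4n}.
\end{equation}

Finally, let $k=t/|t|^2-\xi$. Then $\ip{k}{t}=1$ and $\ip{k}{s+\theta_st}=\theta_s-\ip{s}{\xi}\in\Z$ for all $s\in L'$. Thus $k$ is a nonzero element of $L^*$, and
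$$ |t|^2|\xi|^2=|t|^2|k|^2-1\ge|t|^2\lambda_1(L^*)^2-1. $$
Together with \eqref{eq:concave} and \eqref{eq:slope}, this proves the theorem.
\end{proof}

\section{Tiles of the integer lattice}
\label{sec:tiles}
Let $A$ be an invertible $n\times n$ matrix and $L=A\Z^n$. The polytope $A^{-1}P(L)$ is centrally symmetric and tiles $\R^n$ by $\Z^n$. It is a cell of the piecewise affine potential on $\R^n/\Z^n$ in the K\"ahler class of $|Ay|^2/2$. We write $\|A\|_{\HS}^2=\operatorname{tr}(A^TA)$.

\subsection{The choice of class}
\begin{lemma}
\label{lem:area}
The surface area of $A^{-1}P(L)$ is at most
$$ 2\,\|A\|_{\HS}\Big(\sum_{t\in R(L)}w_t\Big)^{1/2}. $$
\end{lemma}
\begin{proof}
The facet $F_t$ has unit normal $t/|t|$, so the area of $A^{-1}F_t$ is
$$ \frac{|F_t|}{\det L}\cdot\frac{|A^Tt|}{|t|}=2w_t|A^Tt|. $$
By Proposition~\ref{prop:class}, $\sum_tw_t|A^Tt|^2=\|A\|_{\HS}^2$. The lemma follows from the Cauchy-Schwarz inequality.
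\end{proof}

We therefore look for a matrix of small norm for which the total weight is bounded.

\begin{proposition}
\label{prop:random}
There are absolute constants $a,b>0$ such that for all sufficiently large $n$ there is an invertible matrix $A$ for which $L=A\Z^n$ satisfies
\begin{itemize}
\item[(i)] $\|A\|_{\HS}^2\le Cn\log n$,
\item[(ii)] $\lambda_1(L^*)^2\ge an$,
\item[(iii)] $\sum e^{-a|t|^2/4}\le e^{-a/4}$, where the sum is over all $t\in L$ with $0<|t|^2\le bn$.
\end{itemize}
\end{proposition}

We postpone the proof and first derive Theorem~\ref{thm:tile}.

\thmTile*
\begin{proof}
For bounded $n$ we may use the cube. For large $n$, take $A$ as in Proposition~\ref{prop:random}. Since $\sum_tw_t|t|^2=n$, the facet vectors with $|t|^2>bn$ have total weight at most $1/b$. By (iii), the remaining ones satisfy $|t|\ge1$. For these, Theorem~\ref{thm:facet} and (ii) give
$$ w_t=\frac1{2|t|^2}\cdot\frac{|t|\,|F_t|}{\det L}\le\frac{e^{1/(4n)}}2\,e^{-a|t|^2/4}\le e^{-a|t|^2/4}. $$
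Using (iii) once more, we get $\sum_tw_t\le1/b+1$. The theorem now follows from Lemma~\ref{lem:area} and (i).
\end{proof}

\subsection{Random rotations}
Let $U$ be a Haar distributed orthogonal $n\times n$ matrix. For a vector $p=(p_1,\dots,p_n)$ with positive entries, consider the random quadratic form
$$ Q_p(z)=\sum_{i=1}^np_i\,(Uz)_i^2. $$
The first of the following two lemmas will be used for short integer vectors and the second for long ones.

\begin{lemma}
\label{lem:short}
Let $1\le m\le n$ be an integer and $\beta>0$. Then
$$ \E\sum_{z\in\Z^n,\ |z|^2=m}e^{-\beta Q_p(z)}\le2\Big(\frac{3en}m\Big)^m\prod_{i=1}^n\Big(1+\frac{\beta mp_i}n\Big)^{-1/2}. $$
\end{lemma}
\begin{proof}
An integer vector with $|z|^2=m$ has $\ell_1$ norm at most $m$. Splitting it into its positive and negative parts, we see that there are at most $\binom{2n+m}m\le(3en/m)^m$ such vectors.

For each of them, $Uz$ has the law of $\sqrt m\,g/|g|$, where $g$ is a standard Gaussian vector. The direction $g/|g|$ is independent of $|g|$, and $\Prob(|g|^2\le2n)\ge1/2$. Hence
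$$ \frac12\,\E\,e^{-\beta Q_p(z)}\le\E\exp\Big(-\frac{\beta m}{2n}\sum_{i=1}^np_ig_i^2\Big)=\prod_{i=1}^n\Big(1+\frac{\beta mp_i}n\Big)^{-1/2}. \qedhere $$
\end{proof}

\begin{lemma}
\label{lem:long}
Let $\eta,\sigma>0$ and put $\rho(\eta)=1+1/(2\sqrt\eta)$. The expected number of $z\in\Z^n$ with $|z|^2>\eta n$ and $Q_p(z)\le\sigma n$ is at most
$$ \big(2\pi e\,\sigma\,\rho(\eta)^2\big)^{n/2}\prod_{i=1}^np_i^{-1/2}. $$
\end{lemma}
\begin{proof}
Write $\rho=\rho(\eta)$ and $\phi(y)=\Prob(Q_p(y)\le\sigma n)$. The function $\phi$ is radial and non-increasing in $|y|$. If $|z|^2>\eta n$ and $y\in z+[-\frac12,\frac12]^n$, then $|y|\le\rho|z|$, and hence $\phi(z)\le\phi(y/\rho)$. The expectation in question is therefore at most $\rho^n\int\phi$. By Fubini's theorem, $\int\phi$ is the volume of the ellipsoid $\{\sum_ip_iy_i^2\le\sigma n\}$. It remains to recall that a ball of radius $\sqrt{\sigma n}$ has volume at most $(2\pi e\sigma)^{n/2}$.
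\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:random}]
We fix absolute constants in the following order. Let $\eta_0=10^{-6}$, and choose $a\in(0,1)$ with $8\pi e\,a\,\rho(\eta_0)^2\le1$. Put $K=16/a$, and choose $\delta\in(0,1/2)$ with $(eK/\delta)^\delta\le2$. Put $\eta=\delta^2/1100$, and choose $b>0$ with $4\pi e^4\,b\,\rho(\eta)^2\le1$.

Let $M=\lfloor\delta n\rfloor$, and assume $n$ to be so large that $M\ge\delta n/2$. Define $q=(q_1,\dots,q_n)$ by
$$ q_i=\frac{Kn}i\quad(1\le i\le M),\qquad q_{n+1-i}=\Big(\frac in\Big)^3\quad(1\le i\le n/2), $$
and let all other entries equal $1$. The large entries will lengthen the short vectors of $L$, and the small ones those of $L^*$. Since $j!\ge(j/e)^j$ for all $j$,
\begin{equation}
\label{eq:det}
e^{-3n}\le\Big(\frac{n!}{n^n}\Big)^3\le\prod_{i=1}^nq_i\le\Big(\frac{eKn}M\Big)^M\le\Big(\frac{eK}\delta\Big)^{\delta n}\le2^n.
\end{equation}
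We take
$$ A=\operatorname{diag}(\sqrt{q_1},\dots,\sqrt{q_n})\,U. $$
Then $\|A\|_{\HS}^2=\sum_iq_i\le n+Kn(1+\log n)$, which gives (i). The squared lengths of the vectors of $L$ are the values of $Q_q$ on $\Z^n$. Those of $L^*$ are the values of $Q_{1/q}$, where $1/q=(1/q_1,\dots,1/q_n)$. We will show that (ii) and (iii) both hold with probability tending to one as $n\to\infty$.

\emph{Property (ii).} By Lemma~\ref{lem:long} and \eqref{eq:det}, the expected number of $z\in\Z^n$ with $|z|^2>\eta_0n$ and $Q_{1/q}(z)\le an$ is at most
$$ \big(4\pi e\,a\,\rho(\eta_0)^2\big)^{n/2}\le2^{-n/2}. $$
Next, let $1\le m\le\eta_0n$, and apply Lemma~\ref{lem:short} with $p=1/q$ and $\beta=m/n$. For $1\le i\le4m$, the factor with index $n+1-i$ satisfies
$$ 1+\frac{\beta m}{n\,q_{n+1-i}}\ge\frac{m^2n}{i^3}\ge\frac n{64m}, $$
and all other factors are at least one. If $Q_{1/q}(z)\le n$, then $e^me^{-\beta Q_{1/q}(z)}\ge1$. The expected number of $z$ with $|z|^2=m$ and $Q_{1/q}(z)\le n$ is therefore at most
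$$ 2e^m\Big(\frac{3en}m\Big)^m\Big(\frac{64m}n\Big)^{2m}\le2\Big(\frac{10^5\,m}n\Big)^m. $$
This bound is at most $2\cdot10^{-m}$, and it tends to zero for each fixed $m$. By dominated convergence, its sum over $1\le m\le\eta_0n$ tends to zero. Since $a<1$, property (ii) holds with probability tending to one.

\emph{Property (iii).} By Lemma~\ref{lem:long} and \eqref{eq:det}, the expected number of $z\in\Z^n$ with $|z|^2>\eta n$ and $Q_q(z)\le bn$ is at most
$$ \big(2\pi e^4\,b\,\rho(\eta)^2\big)^{n/2}\le2^{-n/2}. $$
With probability tending to one, the sum in (iii) thus involves only vectors $t=Az$ with $|z|^2\le\eta n$. Let $1\le m\le\eta n$, and apply Lemma~\ref{lem:short} with $p=q$ and $\beta=a/4$. As $\beta K=4$,
$$ \prod_{i=1}^M\Big(1+\frac{\beta mq_i}n\Big)=\prod_{i=1}^M\Big(1+\frac{4m}i\Big)=\binom{M+4m}{4m}\ge\Big(\frac M{4m}\Big)^{4m}. $$
It follows that
$$ \E\sum_{|z|^2=m}e^{-aQ_q(z)/4}\le2\Big(\frac{3en}m\Big)^m\Big(\frac{4m}M\Big)^{2m}\le2\Big(\frac{192\,e\,m}{\delta^2n}\Big)^m. $$
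This is at most $2\cdot2^{-m}$, and it tends to zero for each fixed $m$. Hence its sum over $1\le m\le\eta n$ tends to zero. By Markov's inequality, property (iii) holds with probability tending to one, and the proposition follows.
\end{proof}

\end{document}
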